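# Global well-posedness of the periodic Zakharov–Kuznetsov equation in the energy space, and ill-posedness below it

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Zakharov–Kuznetsov equation is unconditionally globally well-posed in $H^s$, $s\ge1$, on every flat two-dimensional torus. In particular, smooth periodic solutions exist for all time. On the square torus we prove norm inflation in $H^s$ for real data and every $0<s<1$, so the threshold $s=1$ is sharp.

## 1. Introduction

Let $\Gamma\subset\mathbb R^2$ be a lattice and $\mathbb T_\Gamma=\mathbb R^2/\Gamma$. We study real solutions of
$$\partial_tu+\partial_x\Delta u=\partial_x(u^2),\qquad u(0)=\phi, \tag{1}$$
on $\mathbb T_\Gamma$. Smooth solutions conserve the mass $\int u^2$ and the energy $\int\frac12|\nabla u|^2+\frac13u^3$. Together these control the $H^1$ norm.

**Known results.** Global well-posedness in $H^1$ was proved on $\mathbb R^2$ by Faminskii [6] and on $\mathbb R\times\mathbb T$ by Molinet and Pilod [13]. On the square torus, local well-posedness was proved

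- for $s>5/3$ by Linares, Panthee, Robert and Tzvetkov [12], who also showed that Picard iteration fails;
- for $s>3/2$ by Schippa [15];
- for $s>1$ by Kinoshita and Schippa [10].

To my knowledge [10] is the best previous result. It misses the energy space, so it leaves global existence open even for smooth data. Its authors note that $s=1$ is the limit of their method. They also note that their proof covers rational tori but not $\sqrt3\,\mathbb T\times\mathbb T$. The norm inflation proved in [10] concerns complex data.

**New results.**

**Theorem 1.** *Let $\Gamma$ be any lattice and let $\phi\in H^1(\mathbb T_\Gamma)$ be real.*

1. *Equation (1) has a solution $u\in C(\mathbb R;H^1)$, which conserves mass and energy. On any interval containing $0$, it is the only real distributional solution in $L^\infty_tH^1$ with datum $\phi$.*
2. *If $\phi\in H^s$ with $s\ge1$, then $u\in C(\mathbb R;H^s)$ and $\|u(t)\|_{H^s}\le Ce^{C|t|}\|\phi\|_{H^s}$. The map $\phi\mapsto u$ is continuous from $H^s$ to $C([-T,T];H^s)$ for every $T$.*
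3. *Two solutions with the same mean satisfy $\|u(t)-v(t)\|_{H^{-1/2}}\le Ce^{C|t|}\|u(0)-v(0)\|_{H^{-1/2}}$.*

*The constants depend only on $\Gamma$, $s$ and a bound for the $H^1$ norms of the data.*

**Theorem 2.** *Let $\Gamma=(2\pi\mathbb Z)^2$ and $0<s<1$. For every $\varepsilon>0$ there are a smooth real solution $u$ of mean zero and a time $0<t<\varepsilon$ such that*
$$\|u(0)\|_{H^s}<\varepsilon,\qquad\|u(t)\|_{H^s}>1/\varepsilon .$$

Thus, for $s>0$, the equation on the square torus is well-posed in $H^s$ if and only if $s\ge1$.

**Method and credit.** The starting point is the symmetrization of Grünrock and Herr [7]. It turns the dispersion relation into $a^3+b^3$ and the resonance function into a sum of two KdV resonance functions. We use this structure twice.

- It yields a trilinear lattice estimate with no logarithmic loss (Proposition 7).
- It suggests equivalent Sobolev norms whose fluxes are small in the directions where that estimate degenerates (Lemma 11). This removes all arithmetic conditions on $\Gamma$.

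Several other ideas are borrowed. The factorization (4) is due to Kinoshita [9]. Frequency-dependent time localization follows [8, 10, 15]. Loomis–Whitney inequalities were brought to this problem in [10], where they are reduced to intersection counts; see also [11]. Semi-algebraic counting is used for the linear flow on $\mathbb R\times\mathbb T$ in [1]. Estimating arbitrary rough solutions directly from the equation is in the spirit of [14]. Theorem 2 follows the resonant-truncation strategy of [4], with a different frequency set and a different transfer mechanism.

## 2. Symmetrization and the geometry of triads

The mean $m$ of a solution is constant in time. Writing $u=m+\tilde u(t,x+2mt,y)$ reduces Theorem 1 to mean zero, which we assume from now on.

Following [7], replace the frequency $(\xi,\eta)$ by $k=(a,b)=(\xi+\eta/\sqrt3,\ \xi-\eta/\sqrt3)$. Then $a+b=2\xi$ and $a^3+b^3=2\xi(\xi^2+\eta^2)$. After rescaling time, (1) becomes
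$$\partial_t\hat u(k)=i\omega(k)\hat u(k)+i\zeta(k)\widehat{u^2}(k),\qquad \omega=a^3+b^3,\quad\zeta=a+b, \tag{2}$$
with $k$ in a lattice $\Lambda$. By the scaling symmetry we may assume $|k|\ge1$ on $\Lambda\setminus\{0\}$. Implicit constants may depend on $\Lambda$. In Sections 2–5, $K,M,N$ denote elements of $\{1,2,4,\dots\}$.

A *triad* is a triple of nonzero vectors $k_j=(a_j,b_j)\in\Lambda$ with $k_1+k_2+k_3=0$. Its resonance function is
$$\Omega=\sum_j\omega(k_j)=3(a_1a_2a_3+b_1b_2b_3). \tag{3}$$
Put $N_*=\max|k_j|$, $K_*=\min|k_j|$, $A=\max|a_j|$, $B=\max|b_j|$, and
$$\alpha=\max_j\frac{|\zeta(k_j)|}{|k_j|},\qquad\beta=\frac{\min(A,B)}{N_*},\qquad\rho=\frac{|\Omega|}{N_*^2K_*},\qquad W=\alpha\beta^{1/2}+\rho .$$
These four quantities are $O(1)$. Also $|k_1||k_2||k_3|\sim N_*^2K_*$ and $\max(A,B)\sim N_*$. All definitions are symmetric under $a\leftrightarrow b$.

Let $g(k)=\frac13\nabla\omega(k)=(a^2,b^2)$, $D=k_1\wedge k_2$ and $F=\sum_ja_jb_j$. Expanding with $a_1^2-a_3^2=-a_2(2a_1+a_2)$ and $a_2^2-a_3^2=-a_1(a_1+2a_2)$ gives
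$$\big(g(k_1)-g(k_3)\big)\wedge\big(g(k_2)-g(k_3)\big)=-DF. \tag{4}$$
Note that $|D|=|k_i\wedge k_j|$ for all $i\ne j$.

**Lemma 3.** *Every triad has the following properties.*

- (a) $|D|\lesssim\alpha N_*K_*$ *and* $\alpha\lesssim|D|/(N_*K_*)+\rho$.
- (b) *If $\beta\le\frac1{10}$ and $B\le A$, then $\alpha\ge\frac12$ and $\min|a_j|\lesssim(\rho+\beta^2)K_*$.*
- (c) $\alpha(K_*/N_*)^{1/2}\lesssim W$.

*Proof.* (a) The first bound follows from $k_i\wedge k_j=\zeta(k_i)b_j-\zeta(k_j)b_i$.

For the second, assume $|k_1|=N_*$ and put $d=|D|/(N_*K_*)$. Choose signs so that the unit vectors $e_j=\pm k_j/|k_j|$ satisfy $e_j\cdot e_1\ge0$. Then $|e_j-e_1|\lesssim d$. The right side of (3) is trilinear in $(k_1,k_2,k_3)$, so $|\omega(e_1)|\lesssim d+\rho$. Since $\omega=\zeta\cdot(a^2-ab+b^2)$, we get $|\zeta(e_1)|\lesssim d+\rho$. The same bound follows for $e_2$ and $e_3$.

(b) The longest vector satisfies $|\zeta|\ge N_*-2B\ge N_*/2$. By (3),
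$$N_*^2\min|a_j|\lesssim|a_1a_2a_3|\le|\Omega|+B^2K_*.$$

(c) This is trivial unless $\beta$ and $\rho$ are both small. In that case, assuming $B\le A$, part (b) gives $K_*\le\min|a_j|+B\le K_*/2+B$. Hence $K_*/N_*\le2\beta$. ∎

## 3. A trilinear estimate without loss

For a set $\mathcal R$ of triads, let $\|\mathcal R\|$ be the best constant in
$$\sum_{\mathcal R}f_1(k_1)f_2(k_2)f_3(k_3)\le\|\mathcal R\|\prod_j\|f_j\|_{\ell^2},\qquad f_j\ge0.$$
By Cauchy–Schwarz,
$$\|\mathcal R\|\le\sqrt n\quad\text{if, for some $j$, each value of $k_j$ occurs in at most $n$ triads of $\mathcal R$.} \tag{5}$$
For $\mu\in\mathbb R$ let
$$\mathcal R_{N,\mu}=\{N\le N_*<2N,\ |\Omega-\mu|\le N\}.$$
This set is empty unless $|\mu|\lesssim N^3$.

**Lemma 4.** *If $|k|\sim N$, then uniformly in $\mu$,*
$$\#\{l\in\Lambda:|l|\le2K,\ |\omega(l)+\omega(k-l)-\mu|\le N\}\lesssim K.$$
*Consequently $\|\mathcal R_{N,\mu}\cap\{K_*\le2K\}\|\lesssim K^{1/2}$ and $\|\mathcal R_{N,\mu}\|\lesssim N^{1/2}$.*

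*Proof.* Write $k=(a,b)$ and $l=(a',b')$. The polynomial $\omega(l)+\omega(k-l)$ has degree two in $l$, with quadratic part $3(aa'^2+bb'^2)$. Fix a basis $e_1,e_2$ of $\Lambda$. A quadratic form is determined by its values at $e_1,e_2,e_1+e_2$. So this form has size $\gtrsim N$ at one of these vectors, say $e$.

Each coset of $\mathbb Ze$ therefore contains $O(1)$ solutions, and $O(K)$ cosets meet the disc. For the consequences, fix the longest vector of the triad and use (5). ∎

We use Davenport's lemma [5]. If a compact set $S\subset\mathbb R^2$ is defined by a bounded number of polynomial inequalities of bounded degree, then
$$\#(S\cap\mathbb Z^2)\lesssim1+\operatorname{area}(S)+|\pi_1S|+|\pi_2S|,$$
where $\pi_1,\pi_2$ are the coordinate projections. Since $\pi_iS=\pi_i\partial S$, a linear change of variables gives
$$\#(S\cap\Lambda)\lesssim1+\operatorname{area}(S)+\operatorname{length}(\partial S).$$

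**Lemma 5.** *Let $P,Q$ be real polynomials of degree at most two, with $|\nabla P|,|\nabla Q|\lesssim N^2$ on $|z|\le2N$. For $0<\delta\le1$, the set*
$$S=\{|z|\le2N:\ |P|\le N,\ |Q|\le N,\ |\nabla P\wedge\nabla Q|\ge\delta N^3\}$$
*contains $O(1/\delta)$ points of $\Lambda$.*

*Proof.* We may assume $S\neq\emptyset$, so $P$ and $Q$ are nonconstant. By Bézout's theorem, $(P,Q)$ is at most four-to-one on $S$. The area formula gives $\operatorname{area}(S)\lesssim1/(\delta N)$.

The boundary of $S$ lies in at most seven algebraic curves of degree at most two. Let $C$ be one of them, with unit tangent $\tau$ at its smooth points. On $C\cap S$,
$$\delta N^3\le|\nabla P\wedge\nabla Q|\lesssim N^2(|\partial_\tau P|+|\partial_\tau Q|).$$
For all but finitely many $t$, the set $C\cap\{P=t\}$ has at most four points. Hence $\int_{C\cap S}|\partial_\tau P|\le8N$, and likewise for $Q$. So $\operatorname{length}(\partial S)\lesssim1/\delta$, and Davenport's lemma applies. ∎

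**Lemma 6.** *For $0<\delta\le1$ we have $\|\mathcal R_{N,\mu}\cap\{|DF|\ge\delta N^3\}\|\lesssim\delta^{-1/2}$.*

*Proof.* We have $\min|a_j|\le A/2$ and $\min|b_j|\le B/2$. So the triangle with vertices $g(k_j)$ has diameter $\gtrsim N^2$, and its two longest sides have length $\sim N^2$. By symmetry it suffices to treat the subset $\mathcal R'$ on which
$$|g(k_1)-g(k_3)|,\ |g(k_2)-g(k_3)|\ge cN^2.$$
This subset is invariant under $k_1\leftrightarrow k_2$.

For fixed $l$, write $k^*=-k-l$ and $E_l=\{k:(k,k^*,l)\in\mathcal R'\}$. For $k\in E_l$, the vector $n_l(k)=g(k+l)-g(l)$ has length $\sim N^2$. Let $d_l(k,p)\in[0,\pi/2]$ be the angle between the lines spanned by $n_l(k)$ and $n_l(p)$. It satisfies the triangle inequality. By (4), there is $\epsilon\sim\delta/N$ such that $d_l(k,k^*)\ge2\epsilon$ for all $k\in E_l$.

For $k,p\in E_l$, at least one of the following holds:
$$\text{(i) }\ d_l(k,p),\,d_l(k^*,p^*)\ge\epsilon;\qquad\text{(ii) }\ d_l(k,p^*),\,d_l(k^*,p)\ge\epsilon.$$
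Indeed, if either distance in (i) is less than $\epsilon$, the triangle inequality gives both bounds in (ii).

Normalize $\|f_j\|_{\ell^2}=1$ and put $f=f_1+f_2$. In case (i), bound $f(k)f(k^*)f(p)f(p^*)$ by $f(k)^2f(p)^2+f(k^*)^2f(p^*)^2$. In case (ii), bound it by $f(k)^2f(p^*)^2+f(k^*)^2f(p)^2$. Cauchy–Schwarz in $l$ then gives
$$\Big(\sum_{\mathcal R'}f_1f_2f_3\Big)^2\le\sum_l\Big(\sum_{k\in E_l}f(k)f(k^*)\Big)^2\le4\sum_{k,p}f(k)^2f(p)^2\,\#\{l:k,p\in E_l,\ d_l(k,p)\ge\epsilon\}.$$

To count these $l$, let $P(l)=\omega(k)+\omega(l)-\omega(k+l)-\mu$, and define $Q$ in the same way with $p$ in place of $k$. These polynomials are quadratic, with gradients $-3n_l(k)$ and $-3n_l(p)$. At each counted point, $|P|,|Q|\le N$ and $|\nabla P\wedge\nabla Q|\gtrsim N^4\epsilon\sim\delta N^3$. By Lemma 5 the count is $O(1/\delta)$. ∎

**Proposition 7.** *For all $N$, $\mu$ and $f_j\ge0$,*
$$\sum_{\mathcal R_{N,\mu}}W\,f_1(k_1)f_2(k_2)f_3(k_3)\lesssim\langle\mu/N\rangle^{1/4}\prod_j\|f_j\|_{\ell^2}.$$

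*Proof.* Put $L=\langle\mu/N\rangle$. We may assume that $L\lesssim N^2$ and, by Lemma 4, that $N$ is large. By Lemma 4, the term $\rho$ in $W$ contributes a constant at most
$$C\sum_K\min\Big(1,\frac L{NK}\Big)K^{1/2}\lesssim1+(L/N)^{1/2}\lesssim L^{1/4}.$$
This also covers the term $\alpha\beta^{1/2}$ wherever $\alpha\lesssim\rho$. By Lemma 3(a), it remains to treat the weight $\alpha\beta^{1/2}$ on triads with $|D|\gtrsim\alpha NK_*$. We show that these contribute $O(1)$.

*Case 1: $\alpha\le\frac12$.* Since $2a_jb_j=\zeta(k_j)^2-|k_j|^2\le-\frac34|k_j|^2$, we have $|F|\gtrsim N^2$. Thus $|DF|\gtrsim\alpha N^3$. By Lemma 6, the triads with $\alpha\sim2^{-n}$ contribute $O(2^{-n}2^{n/2})$. This is summable over $n\ge1$.

*Case 2: $\alpha>\frac12$ and $|F|\ge N$.* By symmetry assume $B\le A$. We claim that
$$|DF|\gtrsim N^2B\sim\beta N^3.$$
This is immediate if $K_*\ge B/10$. Otherwise, suppose $|k_3|=K_*<B/10$. Then $a_1,a_2$ have opposite signs and moduli at least $0.9A$. Likewise $b_1,b_2$ have opposite signs and moduli at least $0.9B$. Hence $|F|\ge AB$, and the claim follows from $|D|\gtrsim N$.

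On the triads with $2^n\le B<2^{n+1}$, $n\in\mathbb Z$, the weight $\beta^{1/2}$ therefore cancels the constant in Lemma 6. On each such triad, two of the $|b_j|$ lie in $[2^{n-1},2^{n+1})$. We restrict the corresponding two functions to this range and sum over $n$ by Cauchy–Schwarz.

*Case 3: $|F|<N$.* Fix $k_1$ and regard $(\Omega/3,F)$ as a function of $k_2$. Its Jacobian is $-a_1(a_2-a_3)^2+b_1(b_2-b_3)^2$. This equals $J_1$, where
$$J_j=4(a_1a_2a_3-b_1b_2b_3)-(a_j^3-b_j^3).$$
Fixing $k_j$ instead gives the Jacobian $\pm J_j$.

We have $\sum_jJ_j=9(a_1a_2a_3-b_1b_2b_3)$. If all $J_j$ vanish, it follows that $a_j=b_j$ for all $j$, and then $F=\sum a_j^2$. So $F,J_1,J_2,J_3$ have no common real zero on $\{k_1+k_2+k_3=0\}$ except the origin. By homogeneity and compactness,
$$N_*|F|+\max_j|J_j|\gtrsim N_*^3.$$
In Case 3, therefore, $|J_j|\gtrsim N^3$ for some $j$. On this subset, Lemma 5 with $P=\Omega-\mu$ and $Q=F$ shows that each value of $k_j$ occurs $O(1)$ times. Now apply (5). ∎

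## 4. Space-time estimates

Let $U(t)$ be the Fourier multiplier $e^{it\omega}$, and let $\mathcal Lf=U(t)\partial_t(U(-t)f)$. Write $f_M=P_Mf$ for the sharp projection to $M\le|k|<2M$, and $L^2_I$ for the space-time $L^2$ space over a time interval $I$. Define
$$\|f\|_I^2=|I|^{-1}\|f\|_{L^2_I}^2+|I|\,\|\mathcal Lf\|_{L^2_I}^2.$$
Reflect $U(-t)f$ evenly across an endpoint of $I$ and expand in a Fourier series in time. This gives, on $I$,
$$f(t)=\sum_{n\in\mathbb Z}e^{i\pi nt/|I|}U(t)f^{(n)},\qquad\sum_n\langle n\rangle^{1/4}\|f^{(n)}\|_2\lesssim\Big(\sum_n\langle n\rangle^2\|f^{(n)}\|_2^2\Big)^{1/2}\lesssim\|f\|_I. \tag{6}$$
The $f^{(n)}$ inherit the frequency support of $f$.

**Lemma 8** (compare [15]). *If $K\le M/8$ and $|I|\le1/M$, then*
$$\|z_Kw_M\|_{L^2_I}\lesssim(K/M)^{1/2}\|z_K\|_I\|w_M\|_I.$$

*Proof.* By (6) it suffices to treat free solutions. Majorizing $1_I$ by a smooth bump of width $\sim1/M$ gives
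$$\int_I\Big|\sum_lc_le^{it\lambda_l}\Big|^2dt\lesssim M^{-1}\sum_{\nu\in\mathbb Z}\Big(\sum_{|\lambda_l-\nu M|\le M}|c_l|\Big)^2.$$
Apply this at each output frequency $k$, with $\lambda_l=\omega(l)+\omega(k-l)$. Since $|k|\sim M$, each inner sum has $O(K)$ terms by Lemma 4. Cauchy–Schwarz and Plancherel finish the proof. ∎

For $0<T\le1$ define
$$\|f\|_{Y_T}^2=\|f\|_{L^\infty([0,T];L^2)}^2+\sup_{I\subset[0,T]}\frac1{|I|}\sum_M\min(|I|,M^{-1})^2\|\mathcal Lf_M\|_{L^2_I}^2.$$
A *Galerkin solution* is a solution of the finite system obtained from (2) by restricting $\hat u$ and the equation to a disc $|k|\le n$.

**Lemma 9.** *Let $u,v$ solve (2), with norms at most $R$ in $L^\infty([0,T];H^1)$. Consider either of the cases*

- (A) *$\sigma\ge1$ and $z=w=u\in L^\infty H^\sigma$, where $u$ may also be a Galerkin solution;*
- (B) *$\sigma=-\frac12$, $z=u+v$ and $w=u-v$.*

*Then $\||\nabla|^\sigma w\|_{Y_T}\lesssim_{R,\sigma}\|w\|_{L^\infty([0,T];H^\sigma)}$.*

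*Proof.* Constants may depend on $R$ and $\sigma$. In both cases $\|\mathcal Lw_M\|_2\lesssim M\|P_M(zw)\|_2$. Fix $I$ and put
$$\kappa_M=\min(1,M|I|),\qquad y_M=\kappa_MM^\sigma\|P_M(zw)\|_{L^2_I}.$$
It suffices to prove $\|y\|_{\ell^2}\lesssim\|w\|_{L^2(I;H^\sigma)}$.

*Step 1: reduction to a paraproduct.* Write
$$zw=c\sum_M\sum_{K\le M/8}z_Kw_M+r,$$
with $c=2$ in case (A) and $c=1$ in case (B). At each time, $\|r\|_{H^\sigma}\lesssim\|w\|_{H^\sigma}$, for the following reasons.

In case (A), $r$ contains only products of comparable frequencies, and we use $\|z_K\|_\infty\lesssim1$ and $\sigma>0$. In case (B), we use
$$\Big\|\sum_{K\le M/8}w_K\Big\|_\infty\lesssim M^{3/2}\|w\|_{H^{-1/2}}$$
for the terms in which $z$ has the higher frequency. For comparable frequencies $K\sim M'\gtrsim M$, we use Bernstein's inequality in the form
$$M^{-1/2}\|P_M(z_Kw_{M'})\|_2\lesssim(M/M')^{1/2}\|w_{M'}\|_{H^{-1/2}}.$$

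*Step 2: the paraproduct.* The products $u^2,v^2$ are bounded in $L^\infty H^{3/4}$. So the equation gives $\|z_K\|_{I'}\lesssim K^{-3/4}$ whenever $|I'|\le1/K$.

If $|I|\le1/M$, apply Lemma 8 on $I$. Otherwise, split $I$ into intervals of length between $1/(2M)$ and $1/M$, apply Lemma 8 on each, and sum the squares. In both cases, for $K\le M/8$,
$$\kappa_MM^\sigma\|z_Kw_M\|_{L^2_I}\lesssim K^{-1/4}\kappa_M^{1/2}\big(M^\sigma\|w_M\|_{L^2_I}+y_M\big).$$
Use this for $K>K_0$, and use $\|z_K\|_\infty\lesssim1$ for $K\le K_0$. For $K_0=K_0(R,\sigma)$ large, we obtain
$$y_M\le x_M+\tfrac1{10}(y_{M/2}+y_M+y_{2M}),\qquad\|x\|_{\ell^2}\lesssim\|w\|_{L^2(I;H^\sigma)},$$
where $y_{1/2}=0$.

*Step 3: absorption.* Since $zw\in L^\infty H^{\sigma-1/4}$, we know that $y_M=O(M^{1/4})$. Multiply the last inequality by $\min(1,M_0/M)^{1/2}$ and take $\ell^2$ norms, which are then finite. The $y$ terms on the right can be absorbed. Let $M_0\to\infty$. ∎

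**Lemma 10.** *Let $m$ be a function on triads with $|m|\le W$, and put*
$$\mathcal T_N(t)=\sum_{N\le N_*<2N}m\,\hat f_1(t,k_1)\hat f_2(t,k_2)\hat f_3(t,k_3).$$
*Then, for $0<T\le1$,*
$$\sum_N\Big|\int_0^T\mathcal T_N\,dt\Big|\lesssim T^{1/12}\prod_j\|f_j\|_{Y_T}.$$

*Proof.* Normalize $\|f_j\|_{Y_T}=1$. After splitting $m$ into three parts, we may assume $|k_3|=K_*$. In $\mathcal T_N$ we may then replace $f_3$ by $\sum_{M\le N}P_Mf_3$. We may also replace $f_1,f_2$ by $\tilde P_Nf_1,\tilde P_Nf_2$, where $\tilde P_N=P_{N/2}+P_N$ and $P_{1/2}=0$. By the definition of $Y_T$, all three functions satisfy $\|\cdot\|_I\lesssim1$ whenever $I\subset[0,T]$ and $|I|\le2/N$.

Take a smooth partition of unity $\chi_i(t)=\chi(Nt-i)$, $i\in\mathbb Z$, with $\chi_i$ supported in $I_i=[(i-1)/N,(i+1)/N]$.

*Interior intervals.* Suppose $I_i\subset[0,T]$. Insert (6) for each factor, and put $n=n_1+n_2+n_3$. The time integral for a given triad is $O(N^{-1}\langle\Omega/N+\pi n/2\rangle^{-2})$. Apply Proposition 7 with $\mu=\nu N$, $\nu\in\mathbb Z$, and use
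$$\sum_\nu\langle\nu+\pi n/2\rangle^{-2}\langle\nu\rangle^{1/4}\lesssim\langle n\rangle^{1/4}\lesssim\prod_j\langle n_j\rangle^{1/4}.$$
This gives
$$\Big|\int\chi_i\mathcal T_N\,dt\Big|\lesssim N^{-1}\|\tilde P_Nf_1\|_{I_i}\|\tilde P_Nf_2\|_{I_i}.$$
Interior intervals exist only if $N\ge2/T$. Hence, for $j=1,2$,
$$\sum_{N}\sum_{I_i\subset[0,T]}N^{-1}\|\tilde P_Nf_j\|_{I_i}^2\lesssim\sum_{N\ge2/T}\Big(\|\tilde P_Nf_j\|^2_{L^2_{[0,T]}}+N^{-2}\|\mathcal L\tilde P_Nf_j\|^2_{L^2_{[0,T]}}\Big)\lesssim T.$$
By Cauchy–Schwarz, the total interior contribution is $O(T)$.

*Boundary intervals.* For each $N$, at most four other indices contribute. For these, use (6) on $J=I_i\cap[0,T]$, together with
$$\Big|\int_J\chi_i(t)e^{\sqrt{-1}\,t\tau}dt\Big|\lesssim\min\big(T,N^{-1}\langle\tau/N\rangle^{-1}\big)\le T^{1/12}N^{-11/12}\langle\tau/N\rangle^{-11/12}.$$
There are $O(N^2)$ nonempty sets $\mathcal R_{N,\nu N}$, each of norm $O(N^{1/2})$ by Lemma 4. The sum of $\langle\nu+c\rangle^{-11/12}$ over these $\nu$ is $O(N^{1/6})$, uniformly in $c\in\mathbb R$. The contribution is therefore
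$$O\big(T^{1/12}N^{-11/12+1/2+1/6}\big)=O\big(T^{1/12}N^{-1/4}\big),$$
which is summable in $N$. ∎

## 5. Proof of Theorem 1

For an even weight $p$, put $E_p(w)=\sum_kp(k)|\hat w(k)|^2$ and $\psi=\zeta p$. In either case of Lemma 9, the equation gives
$$\frac d{dt}E_p(w)=\operatorname{Im}\sum_{\text{triads}}\big(\psi(k_2)+\psi(k_3)\big)\hat z(k_1)\hat w(k_2)\hat w(k_3), \tag{7}$$
provided the sums converge absolutely. When $z=w$, the symbol may be replaced by $\frac23\sum_j\psi(k_j)$.

**Lemma 11.**

- (a) *For $s\ge1$ there is an even weight $p\sim|k|^{2s}$ with $|\sum_j\psi(k_j)|\lesssim WK_*N_*^{2s}$.*
- (b) *There is an even weight $p\sim|k|^{-1}$ with $|\psi(k_2)+\psi(k_3)|\lesssim W|k_1||k_2|^{-1/2}|k_3|^{-1/2}$.*

*Proof.* (a) Take $\psi=a|a|^{2s}+b|b|^{2s}$. Then
$$p(k)=(2s+1)\int_0^1|\tau a-(1-\tau)b|^{2s}d\tau.$$
So $p$ is even, $p\sim|k|^{2s}$ and $|\nabla p|\lesssim|k|^{2s-1}$. Assume $|k_3|=K_*$. Then
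$$\sum_j\psi(k_j)=\zeta(k_1)\big(p(k_1)-p(-k_2)\big)+\zeta(k_3)\big(p(k_3)-p(k_2)\big)=O(\alpha K_*N_*^{2s}).$$
This suffices if $\beta>\frac1{10}$.

Otherwise, assume $B\le A$. For real numbers with $x_1+x_2+x_3=0$, the mean value theorem gives $|\sum x_j|x_j|^{2s}|\lesssim\min|x_j|\max|x_j|^{2s}$. Apply this to the $a_j$ and the $b_j$ separately. By Lemma 3(b),
$$\Big|\sum_j\psi(k_j)\Big|\lesssim N_*^{2s}\min|a_j|+B^{2s}K_*\lesssim(\rho+\beta^2)K_*N_*^{2s}\lesssim WK_*N_*^{2s}.$$

(b) Let $\psi(k)$ be $\zeta(k)/|k|$ truncated to the range $[-\frac12,\frac12]$. Put $p=\psi/\zeta$, with $p=1/|k|$ where $\zeta=0$.

If $|k_1|\ge N_*/4$, then $|k_2||k_3|\lesssim N_*K_*$ and $|\psi(k_j)|\le\alpha$. The claim follows from Lemma 3(c).

If $|k_1|<N_*/4$, then $|k_1|=K_*$ and $|k_2|,|k_3|\ge\frac34N_*$. The angle between $k_2$ and $-k_3$ is acute, and it is $O(\alpha K_*/N_*)$ by Lemma 3(a). Since $\psi$ is an odd Lipschitz function of the direction,
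$$|\psi(k_2)+\psi(k_3)|\lesssim\alpha K_*/N_*.$$
This suffices if $\beta>\frac1{10}$. If $\beta\le\frac1{10}$ and, say, $B\le A$, then $|b_j|\le\frac2{15}|k_j|$ for $j=2,3$. Hence $\psi(k_j)=\frac12\operatorname{sgn}a_j$ for these $j$. The signs of $a_2,a_3$ are opposite, so the symbol vanishes. ∎

**Stability and uniqueness.** Let $u,v$ be distributional solutions with norms at most $R$ in $L^\infty H^1$. Their Fourier coefficients are Lipschitz in time, so they have representatives that are weakly continuous in $H^1$.

Put $z=u+v$ and $w=u-v$, and take $p$ from Lemma 11(b). The sum in (7) converges absolutely, with a bound uniform in $t$, because $\psi$ is bounded and $H^1\subset L^3$. Apply Lemma 10 with $f_1=|\nabla|z$ and $f_2=f_3=|\nabla|^{-1/2}w$. Bound $f_1$ by Lemma 9(A) with $\sigma=1$, applied to $u$ and to $v$. Bound $f_2,f_3$ by Lemma 9(B). We obtain
$$E_p(w(t))\le E_p(w(0))+C_Rt^{1/12}\sup_{[0,t]}E_p(w),\qquad0\le t\le1. \tag{8}$$
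So $E_p(w)$ at most doubles over a time depending only on $R$. Iteration and the symmetry $(t,x,y)\mapsto(-t,-x,-y)$ give
$$\|w(t)\|_{H^{-1/2}}\le Ce^{C_R|t|}\|w(0)\|_{H^{-1/2}}. \tag{9}$$
This proves uniqueness in $L^\infty H^1$.

**Existence and higher norms.** Consider the Galerkin solutions whose data are the truncations of $\phi$. They conserve the mass and the Hamiltonian
$$\tfrac12\sum_k(a^2-ab+b^2)|\hat u(k)|^2+\tfrac13\sum_{\text{triads}}\hat u(k_1)\hat u(k_2)\hat u(k_3).$$
Since $\|u\|_3^3\lesssim\|u\|_2^2\|u\|_{H^1}$, they are global and bounded in $H^1$ by some $R=R(\|\phi\|_{H^1})$.

Take $p$ from Lemma 11(a), and split the symmetrized sum (7) according to which frequency is smallest. Apply Lemma 10 with $|\nabla|u$ in that position and $|\nabla|^su$ in the other two. By Lemma 9(A), inequality (8) holds for $E_p(u)$, with a constant $C_{R,s}$. Thus, uniformly in the truncation,
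$$\|u(t)\|_{H^s}\le Ce^{C_{R,s}|t|}\|\phi\|_{H^s}. \tag{10}$$

The time derivatives of the Galerkin solutions are bounded in $H^{-2}$. By Arzelà–Ascoli, a subsequence converges in $C([-T,T];L^2)$ for every $T$. The limit solves (2), is bounded by $R$ in $H^1$, and satisfies (10) whenever $\phi\in H^s$. Part 3 of the theorem now follows from (9).

**Continuity.** We use the Bona–Smith argument [3]. Let $\phi\in H^s$ with $s\ge1$, and let $u^M$ be the solution with datum $\phi^M=\sum_{K<M}\phi_K$. Apply (9) to $u-u^M$, and apply (10) with exponent $s+1$ to $u^M$. This gives
$$\sup_{|t|\le T}M^s\|u_M(t)\|_2\lesssim M^{s+1/2}\|\phi-\phi^M\|_{H^{-1/2}}+M^{-1}\|\phi^M\|_{H^{s+1}}\lesssim c_M(\phi),$$
where
$$c_M(\phi)=\sum_K\min(K/M,M/K)\,K^s\|\phi_K\|_2.$$
The map $\phi\mapsto(c_M(\phi))_M$ is Lipschitz from $H^s$ to $\ell^2$. So the high-frequency tails of $u$ tend to zero in $L^\infty([-T,T];H^s)$, uniformly for $\phi$ in compact subsets of $H^s$.

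Each Fourier coefficient of $u$ is continuous in $t$. By (9), it also depends continuously on $\phi$, uniformly on $[-T,T]$. Hence $u\in C(\mathbb R;H^s)$ and the solution map is continuous.

Smooth data give smooth solutions, which conserve mass and energy. By density the same holds for $H^1$ data. Restoring the mean preserves these conclusions, since translations act continuously on $H^s$. ∎

## 6. Proof of Theorem 2

We return to the original variables. In this section $k=(\xi,\eta)$, $\omega(k)=\xi(\xi^2+\eta^2)$, and
$$\Theta(k,l)=\omega(k+l)-\omega(k)-\omega(l)=\nabla\omega(k)\cdot l+\tfrac12H_k(l),$$
where $H_k$ is the Hessian quadratic form of $\omega$ at $k$.

A *chain* of length $n$ consists of $k_0,\dots,k_n\in\mathbb R^2$ such that $\Theta(k_j,l_j)=0$ for $0\le j<n$, where $l_j=k_{j+1}-k_j$. Write $k_j=(\xi_j,\eta_j)$ and $l_j=(\delta_j,-\theta_j)$. To a chain we attach the system
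$$c_j'=2i\xi_j(c_{j-1}d_{j-1}+c_{j+1}\bar d_j),\qquad d_j'=2i\delta_jc_{j+1}\bar c_j, \tag{11}$$
in which terms with indices out of range are omitted. Here $c_j$ and $d_j$ are the amplitudes at $k_j$ and $l_j$. Put
$$G(\tau)=\sum_{j\le n}|k_j|^{2s}|c_j(\tau)|^2+\sum_{j<n}|l_j|^{2s}|d_j(\tau)|^2.$$
We first make $G$ grow by an arbitrarily large factor, and then transfer this growth to (1).

### 6.1. A transport lemma

**Lemma 12.** *Let $\gamma_{-1}=\gamma_n=0$, and consider the real system*
$$w_j'=\gamma_{j-1}w_{j-1}-\gamma_jw_{j+1}\quad(0\le j\le n),\qquad\gamma_j'=-w_jw_{j+1}\quad(0\le j<n),$$
*with $w(0)=(1,0,\dots,0)$ and $\gamma_j(0)=1$ for $0\le j<n$. For large $n$, the quantity $X=\sum_jjw_j^2$ satisfies $X(n/6)\ge n/40$.*

*Proof.* Differentiation shows that $\sum w_j^2=1$ and that $\gamma_j^2=\sum_{i\le j}w_i^2$ for $j<n$. In particular the solution is global and $|\gamma_j|\le1$.

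We have $X'=2\sum_{j<n}\gamma_jw_jw_{j+1}$. In $X''$, the terms containing $w_jw_{j+2}$ cancel. Using the formula for $\gamma_j^2$, we get
$$\begin{aligned}X''&=2\sum_{j<n}\big(\gamma_j^2(w_j^2-w_{j+1}^2)-w_j^2w_{j+1}^2\big)\\&=w_0^4+w_n^4+\sum_{j<n}(w_j^2-w_{j+1}^2)^2-2w_n^2\ \ge\ w_0^4-2w_n^2.\end{aligned}$$

The quantity $Z=\sum e^jw_j^2$ satisfies $Z'\le2(e^{1/2}-e^{-1/2})Z\le3Z$. Hence $w_n^2\le e^{-n/2}$ on $[0,n/6]$. Also $|w_0'|\le1$, so $\int_0^1w_0^4\ge\frac15$.

Since $X'(0)=0$, it follows that $X'\ge\frac16$ on $[1,n/6]$ for large $n$. As $X\ge0$, the claim follows. ∎

### 6.2. A real chain with large growth

Set $\xi_0=1$, and define $\delta_j>0$ and $\xi_{j+1}=\xi_j+\delta_j$ by
$$4\delta_j\xi_j\xi_{j+1}=1.$$
The $\delta_j$ decrease strictly, $\delta_j\le\frac14$, and $\xi_{j+1}^3-\xi_j^3=\frac34+\delta_j^3$. Therefore
$$\xi_j\sim\langle j\rangle^{1/3},\qquad\delta_j\sim\langle j\rangle^{-2/3}.$$

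Fix $n$ and take $\eta_0$ large depending on $n$. With $\theta_j=r_j\eta_j$ and $\eta_{j+1}=(1-r_j)\eta_j$, the condition $\Theta(k_j,l_j)=0$ reads
$$\xi_jr_j^2-2\xi_{j+1}r_j+\delta_j+\frac3{4\eta_j^2}=0.$$
Choose the smaller root. As $\eta_j\to\infty$, it tends to $\delta_j/\big(\xi_{j+1}+(\xi_{j+1}^2-\xi_j\delta_j)^{1/2}\big)$. By induction on $j$, for $\eta_0$ large,
$$\frac{\delta_j}{2\xi_{j+1}}<r_j<\frac{\delta_j}{\xi_{j+1}}\le\frac15.$$
In particular $r_j\sim\langle j\rangle^{-1}$.

The resonance condition can also be written as
$$\xi_{j+1}\eta_{j+1}^2=\xi_j\eta_j^2\big(1+\delta_jr_j^2/\xi_j\big)-\tfrac34.$$
Since $\delta_jr_j^2/\xi_j\sim\langle j\rangle^{-3}$ is summable, $\xi_j\eta_j^2\sim\eta_0^2$. Thus, for $\eta_0$ large, and with constants independent of $n$,
$$|k_j|\sim\eta_0\langle j\rangle^{-1/6},\qquad|l_j|\sim\eta_0\langle j\rangle^{-7/6}.$$

Take $w_j,\gamma_j$ from Lemma 12. Direct substitution shows that
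$$c_j=i^j\xi_j^{1/2}w_j,\qquad d_j=\delta_j^{1/2}\gamma_j$$
solve (11). For $0<s<1$, as $n\to\infty$,
$$G(0)\lesssim\eta_0^{2s}\sum_{j<n}\langle j\rangle^{-2/3-7s/3}=\eta_0^{2s}\,o\big(n^{(1-s)/3}\big).$$
On the other hand, $j^{(1-s)/3}\ge n^{(1-s)/3}j/n$ for $0\le j\le n$. So Lemma 12 gives
$$G(n/6)\gtrsim\eta_0^{2s}\sum_j\langle j\rangle^{(1-s)/3}w_j(n/6)^2\gtrsim\eta_0^{2s}n^{(1-s)/3}.$$
Hence
$$G(n/6)/G(0)\to\infty\qquad(n\to\infty). \tag{12}$$

### 6.3. A rational chain with no other resonances

Let $S=\{\pm k_j,\pm l_j\}$. For $\eta_0$ large, our chain has the following properties, which persist under small perturbations.

- The listed points of $S$ are distinct and have nonzero first coordinate.
- Each $H_{k_j}$ is nondegenerate, since its determinant is $12\xi_j^2-4\eta_j^2<0$.
- $H_{k_j}(l_j)<0$ and $H_{k_{j+1}}(l_j)<0$.

For the last property, let $(\xi,\eta)$ be $k_j$ or $k_{j+1}$. Then $\xi\theta_j\le\delta_j\eta_j$ and $\eta\ge\frac45\eta_j$, so
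$$\tfrac12H_{(\xi,\eta)}(l_j)=3\xi\delta_j^2+\theta_j(\xi\theta_j-2\eta\delta_j)\le3\xi\delta_j^2-\tfrac35\delta_j\theta_j\eta_j<0.$$

**Lemma 13.** *There are arbitrarily close chains in $\mathbb Q^2$ with the following property. If $p,q\in S$, $p+q\ne0$ and $\Theta(p,q)=0$, then, up to order and a common sign, $(p,q)$ is one of*
$$(k_j,l_j),\qquad(k_{j+1},-k_j),\qquad(k_{j+1},-l_j).$$

*Proof.* Nearby chains are parametrized by $k_0$ and the slopes $m_0,\dots,m_{n-1}$ of the $l_j$, through
$$l_j=-\frac{2\nabla\omega(k_j)\cdot e_j}{H_{k_j}(e_j)}\,e_j,\qquad e_j=(1,m_j).$$
So all points of $S$ are rational functions of the parameters, with rational coefficients. It suffices to show that no unwanted $\Theta(p,q)$ vanishes identically. We can then choose rational parameters outside finitely many proper algebraic sets.

Assign generation $-1$ to $\pm k_0$, and generation $j$ to $\pm l_j$ and $\pm k_{j+1}$. Unwanted pairs within one generation are covered by
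$$\Theta(p,p)=6\omega(p)\ne0,\qquad\Theta(k_{j+1},l_j)=\Theta(k_{j+1},l_j)+\Theta(k_{j+1},-l_j)=H_{k_{j+1}}(l_j)\ne0.$$

Now let $p\in\{l_j,k_{j+1}\}$, and let $q$ have generation less than $j$. Vary $m_j$ only. Then $q$ is fixed, and $p$ traces an arc of the conic $\Theta(q_0,\cdot)=0$. Here $q_0=k_j$ if $p=l_j$, and $q_0=-k_j$ if $p=k_{j+1}$.

The polynomial $\Theta(q_0,\cdot)$ has nondegenerate Hessian. Its unique critical point is $-q_0/2$, with critical value $-\frac34\omega(q_0)\ne0$. So the conic is irreducible.

If the nonzero quadratic polynomial $\Theta(q,\cdot)$ vanishes on the arc, it is therefore a multiple of $\Theta(q_0,\cdot)$. It has a critical point at $-q/2$, so $q=q_0$. This is one of the allowed pairs. ∎

By (12) and continuous dependence for (11), we may fix a rational chain as in Lemma 13, and a solution of (11) on $[0,\tau_*]$ with $\tau_*=n/6$, for which $G(\tau_*)/G(0)$ is as large as we wish.

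### 6.4. Approximation

Put $A_{k_j}=c_j$, $A_{l_j}=d_j$, $A_{-p}=\bar A_p$, and $A_p=0$ for $p\notin S$. Write $\xi(k)$ for the first coordinate of $k$. By Lemma 13, system (11) says that for every $k\in\mathbb R^2$,
$$A_k'=i\xi(k)\sum_{p+q=k,\ \Theta(p,q)=0}A_pA_q. \tag{13}$$

Fix $h_0>0$. Let $\lambda\to\infty$ through integers with $\lambda S\subset\mathbb Z^2$, and put
$$h=h_0\lambda^{-s},\qquad t_*=\frac{\tau_*}{h\lambda}.$$
Since $s<1$, we have $t_*\to0$. Constants below are independent of $\lambda$. Define
$$v_p=hA_p(h\lambda t)\,e^{i\lambda p\cdot(x,y)+i\lambda^3\omega(p)t},\qquad v=\sum_{p\in S}v_p,\qquad r=-\lambda^{-2}\sum_{\Theta(p,q)\ne0}\frac{\xi(p+q)}{\Theta(p,q)}v_pv_q.$$
Both $v$ and $r$ are real. Let $V=v+r$.

By (13), $(\partial_t+\partial_x\Delta)v$ equals the resonant part of $\partial_x(v^2)$. The expression $(\partial_t+\partial_x\Delta)r$ equals the nonresonant part, plus terms of size $O(h^3\lambda^{-1})$ in which $\partial_t$ falls on the amplitudes. Also $\partial_x(2vr+r^2)=O(h^3\lambda^{-1})$. So, uniformly on $[0,t_*]\times\mathbb T_\Gamma$,
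$$\partial_tV+\partial_x\Delta V-\partial_x(V^2)=O(h^3\lambda^{-1}),\qquad\partial_xV=O(h\lambda),\qquad r=O(h^2\lambda^{-2}).$$

Let $u$ be the global smooth solution with datum $v(0)$, given by Theorem 1. The $L^2$ energy estimate for $u-V$ gives
$$\frac d{dt}\|u-V\|_2\lesssim h\lambda\|u-V\|_2+h^3\lambda^{-1}.$$
Since $h\lambda t_*=\tau_*$ is fixed, Gronwall's inequality yields
$$\|u(t_*)-v(t_*)\|_2=O(h^2\lambda^{-2})=o(h).$$

Normalize $\|f\|_{H^s}^2=\sum\langle k\rangle^{2s}|\hat f(k)|^2$. Keeping only the Fourier coefficients in $\lambda S$ for the lower bound, we conclude that
$$\lim_{\lambda\to\infty}\|u(0)\|_{H^s}^2=2h_0^2G(0),\qquad\liminf_{\lambda\to\infty}\|u(t_*)\|_{H^s}^2\ge2h_0^2G(\tau_*).$$
Choose the chain so that $G(\tau_*)/G(0)>4\varepsilon^{-4}$. Then choose $h_0$ so that $2h_0^2G(0)=\varepsilon^2/2$, and finally take $\lambda$ large. This proves Theorem 2. ∎

## References

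1. E. Başakoğlu, W. Hu, Y. Wang, O. Yılmaz, *Sharp $L^4$ Strichartz estimate for the Zakharov–Kuznetsov equation on $\mathbb R\times\mathbb T$*, arXiv:2610.37805.
2. M. Ben-Artzi, H. Koch, J.-C. Saut, *Dispersion estimates for third order equations in two dimensions*, Comm. Partial Differential Equations 28 (2003). (Cited in [7] for linear transformations of cubic phases.)
3. J. L. Bona, R. Smith, *The initial-value problem for the Korteweg–de Vries equation*, Philos. Trans. Roy. Soc. London A 278 (1975).
4. J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Transfer of energy to high frequencies in the cubic defocusing nonlinear Schrödinger equation*, Invent. Math. 181 (2010).
5. H. Davenport, *On a principle of Lipschitz*, J. London Math. Soc. 26 (1951); corrigendum, 39 (1964).
6. A. V. Faminskii, *The Cauchy problem for the Zakharov–Kuznetsov equation*, Differential Equations 31 (1995).
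7. A. Grünrock, S. Herr, *The Fourier restriction norm method for the Zakharov–Kuznetsov equation*, Discrete Contin. Dyn. Syst. 34 (2014).
8. A. D. Ionescu, C. E. Kenig, D. Tataru, *Global well-posedness of the KP-I initial-value problem in the energy space*, Invent. Math. 173 (2008).
9. S. Kinoshita, *Global well-posedness for the Cauchy problem of the Zakharov–Kuznetsov equation in 2D*, arXiv:1905.01490.
10. S. Kinoshita, R. Schippa, *Loomis–Whitney-type inequalities and low regularity well-posedness of the periodic Zakharov–Kuznetsov equation*, J. Funct. Anal. 280 (2021); arXiv:2003.02694.
11. H. Koch, S. Steinerberger, *Convolution estimates for singular measures and some global nonlinear Brascamp–Lieb inequalities*, arXiv:1404.4536.
12. F. Linares, M. Panthee, T. Robert, N. Tzvetkov, *On the periodic Zakharov–Kuznetsov equation*, arXiv:1809.02027.
13. L. Molinet, D. Pilod, *Bilinear Strichartz estimates for the Zakharov–Kuznetsov equation and applications*, arXiv:1302.2933.
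14. L. Molinet, S. Vento, *Improvement of the energy method for strongly nonresonant dispersive equations and applications*, Anal. PDE 8 (2015).
15. R. Schippa, *On the Cauchy problem for higher dimensional Benjamin–Ono and Zakharov–Kuznetsov equations*, Discrete Contin. Dyn. Syst. 40 (2020).
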